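# Optimal stopping by simulation in fully polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider optimal stopping of an arbitrary stochastic process with horizon $T$ and rewards in $[0,1]$, given only a simulator. We show that the value to accuracy $\varepsilon$, and an $\varepsilon$-optimal policy, can be computed with $O(T\varepsilon^{-C})$ simulated transitions, where $C$ is an absolute constant. Previous general bounds were exponential in $T$ or in $1/\varepsilon$. We also give an exactly unbiased estimator of the value whose expected cost is that of a constant number of sample paths. A lower bound $\Omega(T\varepsilon^{-2-c})$ shows that the dependence on $T$ is optimal and that the Monte Carlo rate $\varepsilon^{-2}$ cannot be attained.

## 1. Introduction

Blanchet, Glynn and Pei [4] used randomized multilevel Monte Carlo to remove the bias caused by one optimization, or one nonlinearity, applied to an expectation. Sequential decision problems nest $T$ such operations. The basic case is optimal stopping, which includes the pricing of Bermudan options. Applying [4] once per stage gives a cost exponential in $T$. We show that this growth can be avoided with no assumption on the process.

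### The problem

Let $(X_t)$ be a Markov chain on $\mathcal X\cup\{\partial\}$, where $\mathcal X$ is any measurable space and $\partial$ is absorbing. Let $\zeta$ be the hitting time of $\partial$. We assume only that
$$\mathbb E_x\zeta\le T\qquad\text{for all }x\in\mathcal X,$$
with $T\ge 1$ known. All functions are measurable and vanish at $\partial$. Given $g:\mathcal X\to[0,1]$, we want
$$V(x)=\sup_\tau \mathbb E_x\,g(X_\tau).$$
Taking the state to be the whole history covers every process with $T$ decision dates. Killing at a constant rate covers discounted problems.

The following operations have unit cost: simulating one transition from a state already received, evaluating $g$ at such a state, drawing a uniform random variable, and a real arithmetic operation, comparison or rounding. Algorithms are *black-box*: they use states in no other way.

### Previous results

For a fixed horizon, multilevel methods nearly reach the rate $\varepsilon^{-2}$, but their bounds grow at least exponentially in $T$.

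- Zhou, Wang, Blanchet and Glynn [16] iterate [4]. Under a non-degeneracy condition, they obtain an unbiased estimator with variance and expected cost $O(10^{T^2})$.
- Syed and Wang [15] remove that condition and obtain cost $O_{T,\delta}(\varepsilon^{-2-\delta})$ for every $\delta>0$. One replication has cost exponential in $T$.
- Şen, Hu and Kuhn [13] obtain $O_T(\varepsilon^{-2}\log^{2T-2}(1/\varepsilon))$.

Beck, Jentzen, Kleinberg and Kruse [3] obtain cost polynomial in $1/\varepsilon$ when a discount factor is held fixed.

For long horizons, the best general bounds I know of are exponential in $1/\varepsilon$.

- Chen and Goldberg [7] obtain $\exp(O(\varepsilon^{-2}))\,T^{O(1/\varepsilon)}$ in the simulator model.
- AmaniHamedani, Aouad, Işık, Kesselheim and Saberi [1] use stronger oracles and allow unbounded rewards. For input size $|I|$, they obtain a $(1-\varepsilon)$-optimal policy in time $\mathrm{poly}\big(|I|^{\log^*|I|+1/\varepsilon}(1/\varepsilon)^{1/\varepsilon^2}\big)$.

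### New results

**Theorem 1.** There are absolute constants $C,K,\alpha>0$ and black-box algorithms with the following guarantees for every instance, every $x\in\mathcal X$ and every $\varepsilon\in(0,1)$.

- **(a) Value.** An estimator $\hat V$ satisfies $\mathbb E(\hat V-V(x))^2\le\varepsilon^2$ and has expected cost at most $KT\varepsilon^{-C}$.
- **(b) Policy.** A randomized stopping rule $\tau$, computed online, satisfies $\mathbb E_xg(X_\tau)\ge V(x)-\varepsilon$. Its expected total cost is at most $KT\varepsilon^{-C}$. The same bound holds for a single decision at any state.
- **(c) No bias.** An estimator $Z$ satisfies $\mathbb EZ=V(x)$ and $\mathbb E|Z|^{1+\alpha}\le 24$, and has expected cost at most $KT$.

Aborting long runs and taking medians turns (a) into an estimate with error at most $\varepsilon$ with probability $1-p$, at worst-case cost $O(T\varepsilon^{-C}\log(2/p))$. The exponent $C$ given by the proof is enormous, so this is a complexity result and does not yet give a practical algorithm.

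The relative-error results of [7] and [1] also become fully polynomial.

**Corollary 2.** Consider $T$ dates with nonnegative, possibly unbounded rewards, whose maximum $g^*$ has finite positive mean. In each case below, a policy earning a fraction $1-\varepsilon$ of the optimal value can be implemented at the stated expected cost.

- **(i)** Given a simulator and a bound $\Gamma\ge\mathbb E(g^*)^2/(\mathbb Eg^*)^2$, as in [7], the cost is $T\,\mathrm{poly}(\Gamma/\varepsilon)$.
- **(ii)** Suppose each observation takes one of $m$ values. Given oracles for the transition probabilities and for $\mathbb E[g^*\mid\text{history}]$, as in [1], the cost is $m\,\mathrm{poly}(T/\varepsilon)$.

The form of the bound in Theorem 1 cannot be improved.

**Theorem 3.** There are absolute constants $c,c',\varepsilon_0>0$ such that the following holds for $\varepsilon<\varepsilon_0$ and $T\ge\log_2(1/\varepsilon)$. Any black-box algorithm that estimates $V(x)$ within $\varepsilon$ with probability $2/3$ on every instance makes at least $c'T\varepsilon^{-2-c}$ simulator calls in the worst case.

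In particular, no unbiased black-box estimator has both variance and expected cost polynomial in $T$. Averaging such an estimator and aborting long runs would contradict Theorem 3 at $T=\log_2(1/\varepsilon)$.

Section 7 proves a separate result with small constants. The classical dual iteration [6] has error at most $2^{-k}$ after $k$ rounds, for every horizon. The expansion of [7] has worst-case error of order $1/k$.

### Idea of the proof

We construct approximations $U_k$ of $V$ with error $8^{-k}$. Each is the mean of a randomized procedure, and each $U_k(X_t)$ is exactly a supermartingale.

Such an approximation lets us discard most decision dates. A date is unnecessary if a later, equally good date is very likely to come. We thin the dates repeatedly, using $\dots,U_{k-7},U_{k-3},U_{k-1}$. At accuracy $8^{-k}$, what remains behaves like a problem with constant horizon, and solving it by brute force gives $U_k$.

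Computing $U_k$ takes only $e^{O(j)}$ evaluations of $U_{k-j}$. The total cost is therefore $Te^{O(k)}$.

## 2. Estimators and skeletons

Write $Pf(x)=\mathbb E_xf(X_1)$, $\|\cdot\|$ for the supremum norm, and $\mathrm{sd}$ for standard deviation. A bounded $f$ is *excessive* if $Pf\le f$.

We use the following standard facts [14]. The value satisfies $V=\max(g,PV)$ and is the least excessive majorant of $g$. It is optimal to stop when $V=g$ for the first time.

We also use a *comparison principle*. If a chain with kernel $Q$ has finite mean lifetime, $0\le\phi\le1$, and a bounded $f$ satisfies $f\le\phi\,Qf$, then $f\le0$. This follows by iterating the inequality.

The *cost* of a procedure is the supremum over inputs of its expected cost, taken to be at least 1. Every call uses fresh randomness. Hence $N$ adaptively chosen calls to a procedure of cost $S$ have expected cost at most $S\,\mathbb EN$.

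**Definition.** A *$\delta$-estimator* is a procedure $x\mapsto\hat U(x)$ whose mean $U$ is excessive, with $\|U-V\|\le\delta$ and $\mathrm{sd}\,\hat U(x)\le\delta$ for all $x$.

For $\delta\ge1$, the constant zero is a $\delta$-estimator.

A *marking* is a function $m:\mathcal X\to[0,1]$. Mark each time $t<\zeta$ independently with probability $m(X_t)$. Let $H(x,\cdot)$ be the law of the state at the first marked time $t\ge0$, this state being $\partial$ if there is no such time. Let $Q$ be the corresponding kernel for $t\ge1$. Then
$$Q=PH,\qquad Hf=mf+(1-m)Qf .$$
The $Q$-chain has mean lifetime at most $T$. By optional stopping, every excessive $f$ satisfies $Hf\le f$ and $Qf\le f$. Conversely, for bounded $F$,
$$QF\le F\quad\Longrightarrow\quad HF\text{ is excessive},\tag{1}$$
because $PHF=QF\le mF+(1-m)QF=HF$.

Let $W=\max(g,QW)$ be the value function of the $Q$-chain. Then $HW$ is the value when only marked times may be used, and $HW\le W\le V$.

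A *source* $\mu$ is either the point mass at a state $x$ or the law $P(x,\cdot)$. Thus $\mu H$ is either $H(x,\cdot)$ or $Q(x,\cdot)$.

Fix $\varepsilon\in(0,1)$ until the end of Section 4.

**Definition.** A *skeleton* with *loss* $e\le\varepsilon$, *margin* $\gamma\in(0,\varepsilon]$ and *noise* $R$ is a marking together with a procedure $\mathsf{Next}$ such that:

- **(S1)** $HW\ge V-e$.
- **(S2)** Some function $G$ satisfies $\|G-V\|\le\varepsilon$ and $G\ge QG+\gamma$ on $\mathcal X$.
- **(S3)** For every source $\mu$, $\mathsf{Next}(\mu)$ returns a pair $(Y,\xi)$ with $Y\sim\mu H$, $\mathbb E\xi=0$ and $\mathrm{sd}(V(Y)-\xi)\le R$.

The cost of the skeleton is the cost of $\mathsf{Next}$.

Condition (S2) says that marks are sparse. The function $G$ is never computed. The variable $\xi$ is a control variate.

The *trivial skeleton* has $m=1$ and $\xi=0$. It has loss $0$, noise $1$ and margin $\varepsilon/T$, with $G(x)=V(x)+\varepsilon\,\mathbb E_x\zeta/T$.

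Suppose a procedure $\hat f$ has bounded mean $f$ and standard deviation at most $v$ everywhere. By (S3) and the triangle inequality,
$$\mathbb E[\hat f(Y)-\xi]=\mu Hf,\qquad \mathrm{sd}(\hat f(Y)-\xi)\le R+\|f-V\|+v.\tag{2}$$

## 3. Thinning a skeleton

In the next lemma, the new margin and noise do not depend on the old ones.

**Lemma 4.** Let $\Lambda\ge64$ be an integer and $\delta=\Lambda\varepsilon$. Suppose we have a $\delta$-estimator of cost $D$, and a skeleton of cost $S$ with parameters $(e,\gamma,R)$, where $e+10\varepsilon/\Lambda\le\varepsilon$. Then we can construct a skeleton with
$$\text{loss } e+10\varepsilon/\Lambda,\qquad\text{margin }\varepsilon/\Lambda^7,\qquad\text{noise }2\delta .$$
For an absolute constant $c_0$, its cost is at most:

- **(a)** $\Lambda^{c_0}(S+D)$, if $\gamma\ge\varepsilon/\Lambda^{14}$ and $R\le2\Lambda^2\varepsilon$;
- **(b)** $\Lambda^{c_0}T$, if the given skeleton is trivial and the estimator is zero.

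**Proof.** Let $U$ be the mean of the estimator. Put
$$\eta=\frac{\varepsilon}{\Lambda},\qquad n=\Lambda^2=\frac{\delta}{\eta},\qquad \sigma=\frac{\gamma}{2\Lambda}\le\min\Big(\gamma,\frac\eta2\Big),$$
$$b=U-QU\ge0,\qquad s=\min(U-g,\,3\delta)\in[-\delta,3\delta].$$
Using (2) and averaging, we can produce unbiased estimates of $U(x)$, $\mu HU$ and $b(x)$ with standard deviation at most $\sigma$. Call these *fine estimates*. Each costs $O\big((R+\delta)^2\sigma^{-2}(S+D)\big)$. In case (b) we take them to be exactly zero, at unit cost.

**Construction.** At each visit to a state $x\ne\partial$, draw the following two objects independently.

- A *label*. Subtract $g(x)$ from a fine estimate of $U(x)$, clip the result to $[-\delta,3\delta]$, and round to the nearest multiple of $\eta$. There are $J=4n+1$ labels. Let $\lambda_\ell(x)$ be the probability of label $\ell$.
- A *cut* indicator. Take a fine estimate $\hat b$ of $b(x)$. Declare a cut with probability $(\hat b+2\sigma)/\eta$, clipped to $[0,1]$. Let $p(x)$ be the overall probability of a cut.

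A *walk* is a $Q$-chain $Y_0,Y_1,\dots$ carrying labels $\ell_t$ and cuts. It ends at the first time $\kappa\ge0$ that is a cut or has $Y_\kappa=\partial$. The label at a final cut is part of the walk.

A *probe* from $(x,\ell)$ is a fresh walk with initial law $Q(x,\cdot)$. It halts and succeeds as soon as it sees label $\ell$. It fails if it ends without doing so.

A visit to $x$ with label $\ell$ is *kept* if it is a cut. Otherwise we run $n$ independent probes from $(x,\ell)$, and keep the visit if at least one fails. Let $a(x)$ be the probability that a visit to $x$ is kept.

The new marking is $m'=ma$, and primes will denote its associated objects. Let $H_a$ be the kernel of the first kept state of the $Q$-chain, counting from time 0. Then
$$H_af=af+(1-a)QH_af,\qquad H'=HH_a,\qquad Q'=QH_a .$$

Let $h_\ell(x)$ be the probability that a walk from $x$ sees label $\ell$. A probe succeeds with probability $z_\ell=Qh_\ell$. Writing $a_\ell$ for the probability of being kept given label $\ell$, we have
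$$h_\ell=\lambda_\ell+(1-\lambda_\ell)(1-p)z_\ell,\qquad a_\ell=1-(1-p)z_\ell^n,\qquad a=\sum_\ell\lambda_\ell a_\ell .\tag{3}$$

**Step 1: bounds for one walk.** Clipping is 1-Lipschitz, so
$$\min\Big(\frac12,\frac{b+\sigma}{\eta}\Big)\le p\le\frac{b+3\sigma}{\eta}.\tag{4}$$
We claim that on $\mathcal X$,
$$p\ge\sigma/\eta,\qquad(1-p)b\le4\eta p,\qquad(1-p)b^2\le8\eta^2p .$$
The first bound is immediate from (4). If $b\le2\eta$, the others follow from $p\ge b/(4\eta)$. If $b>2\eta$, they follow from $p\ge1/2$ and Chebyshev's inequality, which gives $1-p\le\mathbb P(\hat b<\eta)\le4\sigma^2/b^2\le\eta^2/b^2$.

A walk has at most one cut, so $\mathbb E\sum_{t\le\kappa}p(Y_t)\le1$. Let $N\ge\kappa$ be the number of times $t\le\kappa$ with $Y_t\ne\partial$, and let $B=\sum_{t<\kappa}b(Y_t)$. For every initial law,
$$\mathbb EN\le\eta/\sigma,\qquad\mathbb EB\le4\eta,\qquad\mathbb EB^2\le8\eta^2+2(4\eta)^2=40\eta^2.\tag{5}$$
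Here we used $\mathbb E\sum_{t<\kappa}f(Y_t)=\mathbb E\sum_{t\le\kappa}((1-p)f)(Y_t)$, and the Markov property for the cross terms of $B^2$.

**Step 2: the margin.** From (3),
$$a_\ell\le p+n(1-z_\ell),\qquad h_\ell-Qh_\ell\ge\lambda_\ell(1-z_\ell)-p.$$
From (4), (S2) and $\sigma\le\gamma$, we have $p\le(I-Q)(U+3G)/\eta$. Put $M=1+nJ$ and
$$\Phi=n\sum_\ell h_\ell+\frac M\eta(U+3G).$$
These three inequalities give $\Phi\ge a+Q\Phi$.

Let $\Psi=\Phi+1-a$ on $\mathcal X$. Then $a\Psi+(1-a)Q\Phi\le\Phi$, so comparison gives $H_a\Psi\le\Phi$. Hence
$$Q'\Psi\le Q\Phi\le\Phi-a=\Psi-1 .$$
With $L=4M/\eta$, we have $\|\Psi-LV\|\le M+M(\delta+3\varepsilon)/\eta\le L\delta$. Define
$$G'=\Big(1-\frac1\Lambda\Big)V+\frac{\Psi}{L\Lambda}.$$
Then $\|G'-V\|\le\varepsilon$. Since $Q'V\le V$ and $M\le5\Lambda^4$,
$$G'-Q'G'\ge\frac1{L\Lambda}=\frac{\varepsilon}{4M\Lambda^2}\ge\frac{\varepsilon}{\Lambda^7}.$$

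**Step 3: a discarded date has a substitute.** Put $\theta=n/(n+1)$. We claim that, with probability at least $\theta$, a walk from any $x\in\mathcal X$ contains a kept visit with label $\ell_0$.

Let $u_\ell(x)$ be the probability that the walk contains a kept visit with label $\ell$. A visit that is not kept is not a cut, so
$$u_\ell=\lambda_\ell\,[a_\ell+(1-a_\ell)Qu_\ell]+(1-\lambda_\ell)(1-p)Qu_\ell .$$
The function $z^n(1-\theta z)$ increases on $[0,1]$. Therefore
$$a_\ell+(1-a_\ell)\theta z_\ell\ge1-z_\ell^n(1-\theta z_\ell)\ge\theta.\tag{6}$$
By (3) and (6), $f=\theta h_\ell-u_\ell$ satisfies
$$f\le[\lambda_\ell(1-a_\ell)+(1-\lambda_\ell)(1-p)]\,Qf.$$
Comparison gives $u_\ell\ge\theta h_\ell$. Given $\ell_0=\ell$, the probability in the claim is $a_\ell+(1-a_\ell)Qu_\ell$, which is at least $\theta$ by (6).

**Step 4: the loss.** Let $w=H_aW'$. Then $W'=\max(g,Qw)$ and $w=aW'+(1-a)Qw$, so $Qw\le w\le W'$. Put $d=\sup(W-w)^+$. Since $H'W'=Hw$, it suffices to prove $d\le10\eta$.

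Let $\tau^*$ be the optimal stopping time for the $Q$-chain. Since $Qw\le w$, we have $(W-w)(x)\le\mathbb E_x(W-w)(Y_{\tau^*})$. So the supremum defining $d$ may be restricted to states with $W=g$.

Fix such a state $x\in\mathcal X$ and run a walk from it. Let $\rho$ be its first kept time with label $\ell_0$, or $\kappa$ if there is none. Either $\rho$ is kept or $Y_\rho=\partial$.

Consider the process equal to $W'(Y_t)$ when $t$ is kept, and to $Qw(Y_t)$ otherwise. Its initial mean is $w(x)$. It is a supermartingale, because its next value has conditional mean $Qw(Y_t)$. Thus $w(x)\ge\mathbb EW'(Y_\rho)$. Dynkin's formula and (5) give $U(x)\le4\eta+\mathbb EU(Y_\rho)$. Hence
$$U(x)-w(x)\le4\eta+\mathbb E(U-W')(Y_\rho).$$
By (S1), $U-W\le\delta+e\le2\delta$. It follows that $s(x)=U(x)-W(x)$, and that everywhere
$$U-W'\le\min(U-g,\;2\delta+d)\le s+(d-\delta)^+ .$$
Consequently
$$W(x)-w(x)\le4\eta+\mathbb E[s(Y_\rho)-s(x)]+(d-\delta)^+.\tag{7}$$

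Let $\omega_t$ be the error of the fine estimate used for $\ell_t$, so that $|\ell_t-s(Y_t)|\le\eta/2+|\omega_t|$. On the event of Step 3,
$$s(Y_\rho)-s(x)\le\eta+\sum_{t\le\kappa}|\omega_t|.$$
The sum has mean at most $\sigma\,\mathbb EN\le\eta$. The complementary event contributes at most $4\delta/(n+1)\le4\eta$ to the expectation in (7). Thus $d\le10\eta+(d-\delta)^+$. Since $10\eta<\delta$, this forces $d\le10\eta$.

**Step 5: the noise.** To compute $\mathsf{Next}'(\mu)$, run a walk with initial law $\mu H$. Stop at the first time $\tau\le\kappa$ that is kept or has $Y_\tau=\partial$. Return $Y_\tau$, which has law $\mu H'$, together with
$$\xi'=\widehat{U(Y_\tau)}+\sum_{t<\tau}\widehat{b(Y_t)}-\widehat{\mu HU},$$
where the hats denote fresh fine estimates. This is a martingale estimated by inner simulation, in the spirit of Andersen and Broadie [2].

Dynkin's formula gives $\mathbb E\xi'=0$. Moreover,
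$$V(Y_\tau)-\xi'-\mu HU=(V-U)(Y_\tau)-\sum_{t<\tau}b(Y_t)+\text{estimation errors}.$$
Given the walk, the errors are independent and centered. Their sum has second moment at most $\sigma^2(\mathbb EN+2)\le\eta^2$. By (5), the noise is at most $\delta+\sqrt{40}\,\eta+\eta\le2\delta$.

**Step 6: the cost.** For an upper bound, let the main walk continue to $\kappa$. Condition on its history up to a time $t<\kappa$. The length of a probe launched at $t$ has the same law as the time the main walk then takes to see $\ell_t$ again or to end.

For a fixed label, these stretches of the main walk are disjoint. So the expected total length of all probes is at most $nJ\,\mathbb E\kappa$.

In total there are $O(M\eta/\sigma)=O(\Lambda^4\varepsilon/\gamma)$ steps in expectation. Each uses one call of $\mathsf{Next}$ and $O(1)$ fine estimates. The cost is therefore $O(\Lambda^{18}\cdot\Lambda^{34}(S+D))$ in case (a) and $O(\Lambda^4T)$ in case (b). ∎

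## 4. Improving an estimator

On a sparse skeleton, a random tree of constant size, as in Broadie and Glasserman [5], reduces the error. The difficulty is to keep the mean exactly excessive despite sampling bias. We do this by paying a small bonus per step and averaging over the depth.

**Lemma 5.** Suppose we have a $64\varepsilon$-estimator of cost $D$, and a skeleton of cost $S$ with margin $\gamma=\varepsilon/64^7$ and noise $128\varepsilon$. Then we can construct an $8\varepsilon$-estimator of cost at most $K_0(S+D)$, where $K_0$ is an absolute constant.

**Proof.** Put $\delta=64\varepsilon$, $\beta=\gamma/3$, $q=\delta/\beta$ and $N=25q^2$. The integers $q$ and $N$ are absolute constants. Let $\hat F_0$ be the given estimator, and define
$$\hat F_{j+1}(x)=\max\Big\{g(x),\ \beta+\frac1N\sum_{i=1}^N\big(\hat F_j(Y^{(i)})-\xi^{(i)}\big)\Big\},$$
where the pairs $(Y^{(i)},\xi^{(i)})$ are independent outputs of $\mathsf{Next}(P(x,\cdot))$.

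Let $F_j=\mathbb E\hat F_j$ and $d_j=(\delta-j\beta)^+$. We prove by induction that
$$\mathrm{sd}\,\hat F_j\le\delta,\qquad W-d_j\le F_j\le G+2\varepsilon+d_j.\tag{8}$$
This holds for $j=0$. If it holds for $j$, then
$$\|F_j-V\|\le3\varepsilon+d_j\le2\delta.\tag{9}$$
By (2), each summand has standard deviation at most $5\delta$, so their average has standard deviation at most $\beta$. The maximum with $g(x)$ is convex and 1-Lipschitz. Hence $\mathrm{sd}\,\hat F_{j+1}\le\beta$ and
$$\max(g,\beta+QF_j)\le F_{j+1}\le\max(g,\beta+QF_j)+\beta.\tag{10}$$
The lower bound in (8) for $j+1$ follows from $QF_j\ge QW-d_j$. The upper bound follows from $g+\beta\le G+2\varepsilon$ and from (S2), which gives $2\beta+QF_j\le G+2\varepsilon+d_j-\beta$. This completes the induction.

Now put $F=q^{-1}\sum_{j=q}^{2q-1}F_j$. Since $d_j=0$ for $j\ge q$, (9) and (10) give
$$QF\le F+\frac{F_{2q}-F_q}{q}-\beta\le F+\frac{6\varepsilon-\delta}{q}\le F .$$
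By (1), $U'=HF$ is excessive. By (S1), (8) and (9),
$$V-\varepsilon\le HW\le U'\le HV+3\varepsilon\le V+3\varepsilon .$$
To estimate $U'(x)$, estimate each $HF_j(x)$ by averaging $N$ samples of (2), with the point mass at $x$ as source. Then average over $j$. The result has mean $U'(x)$ and standard deviation at most $\beta$.

The whole procedure makes a bounded number of calls to $\mathsf{Next}$ and to the given estimator. ∎

## 5. Proofs of Theorem 1 and Corollary 2

**Proposition 6.** There is an absolute constant $A\ge2$ such that, for every $k\ge0$, we can construct an $8^{-k}$-estimator $\hat U_k$ of cost at most $A^kT$.

**Proof.** We construct $\hat U_k$ and a cost bound $D_k$ by induction. Take $\hat U_0=0$ and $D_0=T$.

For $k\ge1$, put $\varepsilon=8^{-k-1}$ and $\Lambda_i=8^{2^i}$. Let $r\ge1$ be the least integer with $2^r\ge k+1$, so that $2^r\le2k$. Note that
$$\Lambda_i\varepsilon=8^{-(k+1-2^i)},\qquad\Lambda_{i+1}=\Lambda_i^2,\qquad\Lambda_1=64 .$$
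The construction has three stages.

1. Apply Lemma 4(b) to the trivial skeleton with $\Lambda=\Lambda_r$. The zero estimator is allowed because $\Lambda_r\varepsilon\ge1$.
2. For $i=r-1,\dots,1$, apply Lemma 4(a) with $\Lambda=\Lambda_i$ and the estimator $\hat U_{k+1-2^i}$. The preceding application supplies margin $\varepsilon/\Lambda_i^{14}$ and noise $2\Lambda_i^2\varepsilon$, as required. The total loss is at most $10\varepsilon\sum_i\Lambda_i^{-1}<\varepsilon$.
3. Apply Lemma 5 to the last skeleton and $\hat U_{k-1}$. This gives $\hat U_k$.

Let $S_i$ be the cost of the skeleton built with $\Lambda_i$. Then
$$S_r\le\Lambda_r^{c_0}T,\qquad S_i\le\Lambda_i^{c_0}(S_{i+1}+D_{k+1-2^i}),\qquad D_k=K_0(S_1+D_{k-1}).$$
Since $\Lambda_1\cdots\Lambda_i\le\Lambda_i^2$,
$$S_1\le\Lambda_r^{2c_0}D_0+\sum_{i=1}^{r-1}\Lambda_i^{2c_0}D_{k-(2^i-1)} .$$
Also $\Lambda_r\le64^k$ and $\Lambda_i\le64^{2^i-1}$. So for an absolute constant $A\ge2$,
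$$D_k\le\sum_{j=1}^k(A/2)^jD_{k-j}.$$
By induction, $D_k\le A^kT\sum_{j=1}^k2^{-j}\le A^kT$. ∎

**Proof of Theorem 1(a).** The root mean square error of $\hat U_k$ is at most $2\cdot8^{-k}$. Take $k=\lceil\log_8(2/\varepsilon)\rceil$. ∎

**Proof of Theorem 1(b).** Apply Lemma 4(b) with $\Lambda=\max(64,\lceil1/\varepsilon\rceil)$. This gives a skeleton with loss at most $\varepsilon$ and margin $\gamma=\varepsilon/\Lambda^7$. Its marks can be generated online along the observed trajectory. By (S2), their expected number is at most $\|G\|/\gamma\le2/\gamma$.

At each marked time, compute an estimate $\hat V$ of the current value with root mean square error $\varepsilon^2\gamma$. Stop if $g\ge\hat V-2\varepsilon$, and set $\tau=\zeta$ if this never happens.

The work of generating each mark is bounded by that of one call of $\mathsf{Next}$. So both the total cost and the cost of one decision are $T\,\mathrm{poly}(1/\varepsilon)$.

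For the analysis, imagine computing estimates at all marked times. By Markov's inequality, all of them are accurate to within $\varepsilon$, except with probability at most $2\varepsilon$. Let $\tau^*$ be the first marked time with $W=g$, or $\zeta$ if there is none.

When all estimates are accurate, $g(X_\tau)\ge V(X_\tau)-3\varepsilon$. On the same event $\tau\le\tau^*$, because $W\ge V-\varepsilon$. Since $V(X_t)$ is a supermartingale,
$$\mathbb Eg(X_\tau)\ge\mathbb EV(X_{\tau\wedge\tau^*})-5\varepsilon\ge\mathbb Eg(X_{\tau^*})-5\varepsilon=HW(x)-5\varepsilon\ge V(x)-6\varepsilon .$$
Replace $\varepsilon$ by $\varepsilon/6$. ∎

**Proof of Theorem 1(c).** We use the randomization of McLeish [10] and Rhee and Glynn [11], as in [4]. Draw $k\ge0$ with probability $p_k=(1-\frac1{2A})(2A)^{-k}$, and return
$$Z=\frac{\hat U_{k+1}(x)-\hat U_k(x)}{p_k}.$$
The numerator has $L^2$ norm at most $3\cdot8^{-k}$. The expectations therefore telescope absolutely, and $\mathbb EZ=V(x)$. The expected cost is $O(\sum_kp_kA^{k+1}T)=O(T)$. Choose $\alpha\in(0,1)$ with $(2A)^\alpha=2$. Then
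$$\mathbb E|Z|^{1+\alpha}\le\sum_k(3\cdot8^{-k})^{1+\alpha}p_k^{-\alpha}\le18\sum_k4^{-k}=24.\qquad∎$$

**Proof of Corollary 2.** Let $v$ be the optimal value and $\mu=\mathbb Eg^*$.

(i) Stopping at the first reward of at least $\mu/2$ gives $v\ge\mu/(8\Gamma)$, by the Paley–Zygmund inequality. The average $\hat\mu$ of $\lceil4\Gamma/\varepsilon\rceil$ copies of $g^*$ lies in $[\mu/2,2\mu]$ with probability at least $1-\varepsilon$.

Cap the rewards at $L=4\Gamma^2\hat\mu/\varepsilon$. On this event, the cap loses at most
$$\mathbb E(g^*-L)^+\le\frac{\Gamma\mu^2}{4L}\le\varepsilon v,$$
and $L\le64\Gamma^3v/\varepsilon$. Apply Theorem 1(b) to the capped rewards divided by $L$, with accuracy $\varepsilon^2/(64\Gamma^3)$. The resulting policy earns at least $(1-3\varepsilon)v$.

(ii) We use the change of measure by $g^*$ that also appears in [1]. For a history $x$, put $h(x)=\mathbb E[g^*\mid x]$. Histories with $h=0$ yield no reward and can be ignored. Define
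$$\tilde P(x,y)=P(x,y)h(y)/h(x),\qquad\tilde g=g/h\in[0,1].$$
One $\tilde P$-transition costs $O(m)$ oracle calls. Every randomized stopping rule satisfies $\mathbb Eg(X_\tau)=\mu\,\tilde{\mathbb E}\tilde g(X_\tau)$. The best fixed date shows that $v\ge\mu/T$.

Apply Theorem 1(b) to $(\tilde P,\tilde g)$ with accuracy $\varepsilon/T$. The per-decision cost bound holds at every state, so it also bounds the cost under the original law. ∎

## 6. Proof of Theorem 3

The notation in this section is independent of Sections 2–5. We build a chain in which each stage multiplies the signal by $\rho$, but multiplies the information per simulator call by at most $\rho^2/2$.

**The instances.** Let $J=2400$, $h_j=2^{-j}$ and $w=h_J/(2J)$. Let $\chi_0$ be the point mass at $0$, and let $\chi_j$ be uniform on $\{\pm h_j\}$. Put
$$\pi=\frac1{2J}\sum_{j=1}^J(\chi_j+\chi_0),\qquad\nu=\sum_{j=1}^J\frac w{h_j}(\chi_j-\chi_0).$$
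The density $\varphi=d\nu/d\pi$ satisfies $|\varphi|\le1$ and has $\pi$-mean zero. Set
$$\rho=\int u^+\,d\nu=\frac{Jw}2=2^{-J-2}.$$

From a state $(i,u)$ with $i\ge1$, the chain moves to $(i-1,u')$ with $u'\sim\pi+u\nu$. From $(0,u)$ it takes $L$ deterministic steps and is then killed. The last state of this delay has reward $u^+$, and the others have reward zero.

The reward at $(i,u)$ is $c_i\in[0,1]$, where $c_0=0$ and $c_i=c_{i-1}+\rho^{i-1}\int u^+d\pi$. By induction,
$$V(i,u)=\max(c_i,\,c_i+\rho^iu)=c_i+\rho^iu^+.\tag{11}$$
We may assume that every simulator call reveals the reward of the new state.

**Claim.** Start any algorithm with a bounded number of calls at $(i,u)$, where $u\sim\pi$. Let $N$ be its number of calls, and let $M=\mathbb E[\varphi(u)\mid\text{transcript}]$. Then
$$\mathbb EM^2\le I_i\,\mathbb EN,\qquad\text{where } I_i=(\rho^2/2)^i/L .$$

For $i=0$, we have $|M|\le1$, and $M=0$ unless $N\ge L$. This proves the base case.

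Let $i\ge1$, and write $\mathbb P_u$ for the law when the root is $(i,u)$. Generate in advance enough children $(i-1,u_a)$ of the root, together with their subtrees. Under $\mathbb P_0$ these subtrees are independent. They remain independent given the transcript, since each call inspects only one of them.

Let $M_{a,t}$ be the $\mathbb P_0$-conditional mean of $\varphi(u_a)$ after $t$ calls. These are orthogonal mean-zero martingales in $[-1,1]$, and each call changes at most one of them. The likelihood ratio of the transcript under $\mathbb P_u$ with respect to $\mathbb P_0$ is
$$\mathcal L_t(u)=\prod_a(1+uM_{a,t}).$$
We omit $t$ for terminal values. Put
$$A=\sum_aM_a^2,\qquad S_t=\sum_aM_{a,t},\qquad R=A+\max_tS_t^2 .$$
Apply the induction hypothesis to each subtree, treating the others as internal randomness. Then apply Doob's inequality. This gives
$$\mathbb E_0A\le I_{i-1}\mathbb E_0N,\qquad\mathbb E_0R\le5\,\mathbb E_0A.\tag{12}$$

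Fix $j$, write $h=h_j$, and let $\Theta_{j,t}=\frac12(\mathcal L_t(h)+\mathcal L_t(-h))$. Then
$$\Theta_{j,t}\le\cosh(hS_t),\qquad\Theta_j\ge\prod_a(1-h^2M_a^2)^{1/2}\ge1-h^2A .$$
So $|\Theta_j-1|\le h^2R$ on the event $\{h^2R\le1\}$.

For the complementary event, stop when $h|S_t|$ first exceeds 1, or at the end of the algorithm. At that time the event $\{h^2R>1\}$ is determined, and $\Theta_{j,t}\le\cosh2<4$. Optional stopping gives $\mathbb E_0[\Theta_j;h^2R>1]\le4\,\mathbb P_0(h^2R>1)$. Combining the two cases,
$$\mathbb E_0\frac{(\Theta_j-1)^2}{\Theta_j+1}\le5\,\mathbb E_0\min(1,h_j^4R^2).$$

Summing two geometric series gives $\sum_j\min(h_j^{-2},h_j^2R^2)\le3R$. By Bayes' rule and the Cauchy–Schwarz inequality,
$$\mathbb EM^2=\mathbb E_0\frac{\big(\sum_j(w/h_j)(\Theta_j-1)\big)^2}{\frac1{2J}\sum_j(\Theta_j+1)}\le2Jw^2\sum_jh_j^{-2}\,\mathbb E_0\frac{(\Theta_j-1)^2}{\Theta_j+1}\le30Jw^2\,\mathbb E_0R .$$
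Since $\pi(\{0\})=1/2$, we have $\mathbb E_0N\le2\,\mathbb EN$. By (12), $\mathbb EM^2\le300Jw^2I_{i-1}\mathbb EN$. Finally, $300Jw^2=1200\rho^2/J=\rho^2/2$. This proves the claim.

**Conclusion.** Let $\varepsilon<\rho/4$, and let $d\ge1$ be the largest integer with $\rho^d>4\varepsilon$. Use the states with $i\le d$, and take $L=\lfloor T\rfloor-d-1\ge T/2$. The lifetime is then at most $T$.

By (11), the values at $(d,0)$ and $(d,\frac12)$ differ by more than $2\varepsilon$. For a successful algorithm, the two transcript laws therefore have total variation distance at least $1/3$. Pinsker's inequality, the bound $-\log(1+y)\le-y+y^2$ for $|y|\le\frac12$, and (12) give
$$\frac29\le-\mathbb E_0\log\mathcal L(\tfrac12)\le\frac14\,\mathbb E_0A\le\frac14I_{d-1}\,\mathbb E_0N .$$
With $c=1/(J+2)$ we have $2/\rho^2=\rho^{-2-c}$. Since $\rho^{d+1}\le4\varepsilon$,
$$\mathbb E_0N\ge\frac49\,T\Big(\frac{\rho^2}{4\varepsilon}\Big)^{2+c}.\qquad∎$$

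## 7. The dual iteration converges geometrically

For an excessive $U\ge g$, let $M^U_t=\sum_{i<t}\big(U(X_{i+1})-PU(X_i)\big)$. The dual bound of Rogers [12] and Haugh and Kogan [8] is
$$\mathcal DU(x)=\mathbb E_x\max_{0\le t\le\zeta}\big(g(X_t)-M_t^U\big).$$
Chen and Glasserman [6] studied its iteration, with a guarantee that requires a number of rounds growing with the horizon.

**Theorem 7.** The function $\mathcal DU$ is again an excessive majorant of $g$, and $\|\mathcal DU-V\|\le\frac12\|U-V\|$. In particular, $0\le\mathcal D^k1-V\le2^{-k}$ for every instance.

**Proof.** Put $B_t=\sum_{i<t}(U-PU)(X_i)$, which is nondecreasing and predictable. Then
$$\mathcal DU(x)=U(x)-\mathbb E_x\min_t\big[B_t+(U-g)(X_t)\big]\le U(x).\tag{13}$$
In the definition of $\mathcal DU$, taking $t=0$ gives $\mathcal DU\ge g$, and restricting to $t\ge1$ gives $\mathcal DU\ge P\mathcal DU$. Thus $\mathcal DU\ge V$.

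The rest is a prophet inequality in the style of Hill and Kertz [9]. Let $\Delta=\|U-V\|$, which we may assume positive, and let $y=(U-V)(x)$. The process $Z_t=B_t+(U-V)(X_t)$ is a submartingale with $Z_0=y$ and $B_t\le Z_t\le B_t+\Delta$.

For $0\le z<y$, let $\tau\le\zeta$ be the first time that $Z_t\le z$ or $B_{t+1}>z$. Then $B_\tau\le z$, so $Z_\tau\le z+\Delta$. If $Z_\tau>z$, then $Z_t>z$ for every $t$. Therefore
$$y\le\mathbb EZ_\tau\le z+\Delta\,\mathbb P\big(\min_tZ_t>z\big).$$
Integrating over $z$ gives $\mathbb E\min_tZ_t\ge y^2/(2\Delta)$. By (13) and $g\le V$,
$$\mathcal DU(x)-V(x)\le y-\frac{y^2}{2\Delta}\le\frac\Delta2.\qquad∎$$

By Theorems 1 and 3, the optimal exponent of $1/\varepsilon$ for general optimal stopping is finite and strictly greater than 2. Its value remains open.
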